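\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sL}{\mathsf L}
\newcommand{\sU}{\mathsf U}
\newcommand{\sR}{\mathsf R}
\newcommand{\av}[1]{\langle #1\rangle}
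\newcommand{\sn}[1]{[\![#1]\!]}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Validity of Whitham modulation with shocks for periodic traveling
wave solutions of systems of viscous conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
{\bf 2020 MR Subject Classification}: 35B25, 35B35, 35B10, 35L67.
\end{center}

\begin{abstract}
We justify the Whitham averaged system in the vanishing viscosity limit,
under spectral stability conditions, for parabolic systems with any
number of conservation laws in any dimension. The modulation may have
arbitrary amplitude and may contain a curved shock, or defect, of
arbitrary strength. The matched WKB expansion is valid to all orders on
the whole of the given time interval. This resolves problems posed by
Oh--Zumbrun, Johnson--Zumbrun and M\'etivier--Zumbrun.
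\end{abstract}

\section{Introduction}\label{intro}

The wavelength of a periodic traveling wave of a viscous conservation
law is proportional to the viscosity $\eps$. As $\eps\to0$ the wave
becomes a rapid oscillation of large amplitude, and a modulated train of
such waves is not governed by the inviscid equation. Formal WKB expansion
\cite{W,Se,OZ} predicts instead that $u\approx U(p(X),\Psi(X)/\eps)$,
$X=(t,x)$, where the wave parameters $p$ and the phase $\Psi$ solve the
\emph{Whitham averaged system}
\begin{equation}\label{whitham}
\sum_{\mu=0}^d\p_\mu F^\mu(p)=0,\qquad \nabla_X\Psi=K(p).
\end{equation}
Here $F^0$ is the mean of the conserved quantities, $F^1,\dots,F^d$ are
the mean fluxes, and $K$ is the space-time wave vector.

Johnson and Zumbrun \cite{JZ} proved that a single spectrally stable wave
is nonlinearly stable. Following Oh and Zumbrun \cite{OZ}, they asked for
a justification of the WKB expansion comparable to the theory of curved
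viscous shocks of Gu\`es, M\'etivier, Williams and Zumbrun
\cite{GMWZ1,GMWZ2}. Much has since been learned about modulations whose
parameters stay near those of one wave; see
\cite{DSSS,NR,JNRZ,RW,AdR}. At large amplitude the closest result is that
of M\'etivier and Zumbrun \cite{MZ3}, who treat smooth modulations for
reaction diffusion systems with scalar diffusion. They leave open the
cases of conservation laws, of nonscalar diffusion, and of nonlocalized
modulations.

There is a further issue. System \eqref{whitham} is quasilinear
hyperbolic, so its solutions typically contain shocks. In the pattern
these appear as \emph{defects}, thin layers across which the wave vector
and the means jump \cite{HK,SS}. The rigorous results on defects known to
us, such as \cite{DSSS,SS,BNSZ}, concern a planar defect between two
fixed waves.

In this paper we show that spectral stability implies validity of
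\eqref{whitham} at arbitrary amplitude, both for smooth solutions and for
solutions with a curved shock. The dimension, the number of conservation
laws and the constant viscosity matrix are arbitrary, and no localization
is imposed. The shock may be of Lax type or, like a source defect,
undercompressive.

The main difficulty is the linearized estimate. Near a defect the
coefficients oscillate in the tangential variables as well as the normal
one. The resolvent equation is then a partial differential equation, and
the conjugation to constant-coefficient ODE on which
\cite{MZ1,GMWZ1,GMWZ2,MZ3} rest is not available.

Our starting point is that any bound polynomial in $1/\eps$ will do,
since approximate solutions exist to all orders. For such a bound, two
simple constructions together cover all frequencies. Measure frequency on
the scale of the wavelength, and fix a small $\delta>0$. At Bloch
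frequencies above $\eps^\delta$ one may freeze the coefficients, because
the frozen resolvents grow only polynomially. Below $\eps^\delta$ the
formal expansion gains a factor $\eps^\delta$ at each order. It reduces
the problem, with arbitrarily small error, to a finite-dimensional
hyperbolic transmission problem with viscous corrections, which can be
handled by a Kreiss symmetrizer.

\subsection{Equations and assumptions}

Consider a parabolic system
\begin{equation}\label{pde}
u_t+\sum_{j=1}^d f^j(u)_{x_j}=\eps B\Delta_xu+\eps^{-1}g(u,\eps\nabla_xu),
\qquad u\in\R^n,\quad x\in\R^d,\quad d\ge1 .
\end{equation}
Let $\Pi$ be the projection onto the first $r$ coordinates,
$0\le r\le n$. We assume:

\smallskip
(H1) $f^j$ and $g$ are $C^\infty$ near the range of the solutions
considered, $\Pi g\equiv0$, and the eigenvalues of the constant matrix
$B$ have positive real part.
\smallskip

\noindent
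The conservation laws of \cite{JZ} are the case $r=n$, $B=I$. Reaction
diffusion systems are the case $r=0$, $f^j=0$. With $f^0(u)=u$, we write
\eqref{pde} as $\cN(u;\eps\p_X)=0$, where
\[
\cN(u;D):=\sum_{\mu=0}^dD_\mu f^\mu(u)-B\sum_{j=1}^dD_j^2u
-g(u,D_1u,\dots,D_du).
\]
The linearization in $u$ is denoted $\cN'(u;D)$.

A \emph{periodic wave} is a solution $U(K\cdot X/\eps)$, with $U$ a
nonconstant function of $\theta\in\T=\R/2\pi\Z$ and
$(K_1,\dots,K_d)\ne0$. Thus $\cN(U;K\p_\theta)=0$. We consider a smooth
family $(U,K)(p)$ of waves, indexed by a manifold of dimension $d+r$, and
set $F^\mu=\Pi\av{f^\mu(U)}$, where $\av\cdot$ is the mean in $\theta$.
Let $\cL=\cN'(U;K\p_\theta)$, and let $\cN_K$ be the derivative of
$\cN(U;K\p_\theta)$ in $K$. The usual transversality condition
\cite{Se,OZ,JZ} reads:

\smallskip
(H2) The map $(V,\dot K)\mapsto\cL V+\cN_K\dot K$ has range
$\{R:\Pi\av R=0\}$, and
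$(a,\dot p)\mapsto(aU_\theta+dU\dot p,\,dK\dot p)$ is an isomorphism onto
its kernel.

\subsubsection{Linearized equations and stability conditions}

The linearization of \eqref{whitham} is
\begin{equation}\label{linW}
dK\,\dot p-\nabla_X\Phi=0,\qquad \sum_\mu\p_\mu(dF^\mu\dot p)=0 .
\end{equation}
Let $\cD(\zeta)$ be the determinant of
$(\Phi,\dot p)\mapsto(dK\dot p-\Phi\zeta,\ \sum\zeta_\mu dF^\mu\dot p)$.
It is a real homogeneous polynomial of degree $r+1$. As in \cite{JZ} we
assume strict hyperbolicity:

\smallskip
(H3) $\cD(1,0)\ne0$, and $\cD(\cdot,\xi)$ has $r+1$ distinct real roots
for each $\xi\in\R^d\setminus\{0\}$.
\smallskip

Throughout, the time component of a frequency is $\zeta_0=\tau-i\gamma$,
the other components are real, and $\lambda=i\zeta_0=\gamma+i\tau$.
Define the Bloch operators on $L^2(\T)$ by
\[
\cL(\zeta):=\cN'(U;K\p_\theta+i\zeta)=:\lambda-L_\xi,\qquad
\zeta=(\zeta_0,\xi).
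\]
We impose the diffusive spectral stability conditions:

\smallskip
(D1) $\cL(\zeta)$ is invertible for $\gamma\ge0$, $\zeta\notin\Z K$.

(D2) $\Re\spec(L_\xi)\le-c|\xi|^2$ for some $c>0$ and all small $\xi$.

(D3) $0$ is an eigenvalue of $L_0$ of algebraic multiplicity $r+1$.
\smallskip

\noindent
The lattice $\Z K$ appears because
$\cL(\zeta+K)=e^{-i\theta}\cL(\zeta)e^{i\theta}$. The zero eigenvalue
need not be semisimple.

Write $X=(X',x_d)$, and $\p'$ or $\nabla'$ for derivatives in $X'$. Given
a slope $s\in\R^d$, we use coordinates $(X',y)$ with $y=x_d-s\cdot X'$.
In these, $K$ has normal part $K_d$, and
\[
K':=(K_0,\dots,K_{d-1})+sK_d,\qquad F':=(F^0,\dots,F^{d-1}),\qquad
F^y:=F^d-s\cdot F'
\]
are the tangential wave vector and the tangential and normal fluxes. We
define $f^y$ likewise. Call $s$ \emph{noncharacteristic} if
$\cD(-s,1)\ne0$. This says exactly that
\begin{equation}\label{nonchar}
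\dot p\mapsto(dK'\dot p,\ dF^y\dot p)\quad\text{is invertible.}
\end{equation}
With frozen coefficients and $\p'$ replaced by $i\zeta'$, system
\eqref{linW} then becomes
\begin{equation}\label{H1}
\p_yc=H_1(\zeta')c,\qquad c=(\Phi,q),\quad q:=dF^y\dot p,
\end{equation}
and $\det(i\xi-H_1(\zeta'))$ is a nonzero constant multiple of
$\cD(\zeta'-s\xi,\xi)$.

\subsubsection{Defects}

Fix a smooth $\chi_+$ equal to $0$ for $z\le0$ and to $1$ for $z\ge1$,
and put $\chi_-(z)=\chi_+(-z)$. Fix $b>0$ and let
$\cY=e^{-b\av z}\mathcal S(\R\times\T)$, where $\mathcal S$ is the
Schwartz class. For independent variables we use the usual notation
$\av z=(1+|z|^2)^{1/2}$.

A \emph{defect} of slope $s$ between the waves $p^\pm$ is a solution
$\sU(y/\eps,K'\cdot X'/\eps)$ of \eqref{pde}, where $K'$ is the common
tangential wave vector of $p^+$ and $p^-$, and
\begin{equation}\label{defect}
\sU(z,\theta)=\sum_\pm\chi_\pm(z)\,U(p^\pm,\theta+K_d^\pm z)+W(z,\theta),
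\qquad W\in\cY .
\end{equation}
The profile equation is
\[
\cG(s,K',p^+,p^-,W):=\cN(\sU;K'\p_\theta-s\p_z,\p_z)=0,
\]
and $\cG$ takes values in $\cY$. When $K_d^+\ne K_d^-$, asymptotic phase
shifts can be removed by translating $z$ and $\theta$, which is why none
appear in \eqref{defect}. Set
\[
\sL(\zeta'):=\cN'(\sU;K'\p_\theta-s\p_z+i\zeta',\p_z),\qquad \sL:=\sL(0).
\]
We assume:

\smallskip
(S1) $K'\ne0$, $K_d^+\ne K_d^-$, and $s$ is noncharacteristic for $p^+$
and $p^-$.

(S2) $\sL$ is injective and Fredholm on $e^{-b\av z}L^2(\R\times\T)$.
Let $\ell$ be the codimension of its range.

(S3) $\sL(\zeta')$ is invertible on $L^2(\R\times\T)$ for $\gamma\ge0$,
$\zeta'\notin\Z K'$.
\smallskip

The existence of a defect is the jump condition for \eqref{whitham}. We
linearize it as follows. Values $(\nabla'\Phi^\pm,q^\pm)$ determine
$\dot p^\pm$ through \eqref{nonchar}, with
$dK'\dot p^\pm=\nabla'\Phi^\pm$. They determine $(\dot s,\dot K')$
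through
\begin{equation}\label{match}
\dot K'-K_d^\pm\dot s=\nabla'\Phi^\pm .
\end{equation}
The derivative of $\cG$ in the direction
$(\dot s,\dot K',\dot p^+,\dot p^-,0)$ has a class in
$\operatorname{coker}\sL\simeq\C^\ell$. With $\nabla'=i\zeta'$ we denote
this class by $\Gamma_0(\zeta')c$, where $c=(c^+,c^-)$. For $\gamma>0$,
let $E(\zeta')$ be the space of values at $y=0$ of pairs of solutions of
\eqref{H1} for $p^\pm$ that decay as $y\to\pm\infty$. Our last assumption
is the uniform Lopatinski condition:

\smallskip
(S4) For $|\zeta'|=1$ and $\gamma>0$, the restriction of
$\Gamma_0(\zeta')$ to $E(\zeta')$ is an isomorphism onto $\C^\ell$ with
uniformly bounded inverse.

\begin{remark}
Conditions (S2)--(S4) are transversality, spectral stability and inviscid
stability, the three components of the uniform Evans condition of
\cite{GMWZ1,GMWZ2}. Since $\Pi\int\av\cG\,dz=[F^y]$, a defect satisfies
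the Rankine--Hugoniot relations $[F^y]=0$, and $\ell\ge r$. In the Lax
case $\ell=r$ we have $\Gamma_0c=[q]-\dot s\cdot[F']$, and (S4) is
Majda's condition \cite{Ma} for \eqref{whitham}. If $\ell>r$ there are
additional kinetic relations, as for the sources of \cite{SS}. For sinks
of reaction diffusion systems, $r=\ell=0$ and $E=\{0\}$, so (S4) is
automatic.
\end{remark}

\begin{definition}\label{adm}
An \emph{admissible solution} consists of the following objects, defined
for $t$ in a neighborhood of $[0,T]$:
\begin{itemize}
\item a front $\Sigma=\{x_d=\sigma(X')\}$;
\item smooth solutions $(p^\pm,\Psi^\pm)$ of \eqref{whitham} on
$\Omega^\pm=\{\pm(x_d-\sigma)\ge0\}$, with $\Psi^+=\Psi^-$ on $\Sigma$;
\item a smooth family of defects of slope $\nabla'\sigma(X')$ between the
traces of $p^\pm$.
\end{itemize}
We require that $p^\pm$, $\nabla'\sigma$ and $W$ (with values in $\cY$)
have bounded derivatives of all orders, and that the waves and defects
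lie in compact sets on which (H2)--(H3), (D1)--(D3) and (S1)--(S4) hold
uniformly. A smooth solution with no front is also allowed. In that case
everything referring to $\Sigma$ is to be omitted.
\end{definition}

A \emph{composite function} based on an admissible solution is a function
\begin{equation}\label{comp}
u_a=\sum_\pm\chi_\pm(z)\,U^{\pm,\eps}\Big(X,\frac{\Psi^{\pm,\eps}}\eps\Big)
+W^\eps\Big(X',z,\frac{\Psi^{0,\eps}}\eps\Big),\qquad
z=\frac{x_d-\sigma^\eps(X')}\eps .
\end{equation}
Here $U^{\pm,\eps},\Psi^{\pm,\eps},W^\eps,\sigma^\eps$ differ from
$U(p^\pm),\Psi^\pm,W,\sigma$ by $\eps$ times functions of $(\eps,X)$ that
are bounded with all derivatives, with values in $C^\infty(\T)$, $\R$,
$\cY$ and $\R$ respectively. The outer functions are extended smoothly
across $\Sigma$. The phases $\Psi^{\pm,\eps}$ are required to agree on
$x_d=\sigma^\eps$, and $\Psi^{0,\eps}(X')$ is their common value there.

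\subsection{Main result}

Let $|v|_*=\sup_x(|v|+\eps|\nabla_xv|)$.

\begin{theorem}\label{main}
Assume (H1), and let an admissible solution be given. There is an integer
$N$, and for each integer $M>2N$ a composite function $u_a$ with
$\cN(u_a;\eps\p_X)=O(\eps^M)$, having the following property. If $\eps$
is sufficiently small and $|u_0-u_a(0)|_*\le\eps^M$, then the solution
$u$ of \eqref{pde} with data $u_0$ exists on $[0,T]$, and
\begin{equation}\label{mainest}
\sup_{0\le t\le T}|u-u_a|_*(t)\le C\eps^{M-N}.
\end{equation}
In particular, for certain bounded smooth phase shifts $\Psi_1^\pm$,
\begin{equation}\label{leading}
\big|u-U(p^\pm,\eps^{-1}\Psi^\pm+\Psi_1^\pm)\big|
\le C\big(\eps+e^{-b|x_d-\sigma|/\eps}\big)
\quad\text{on }\Omega^\pm,\ 0\le t\le T,
\end{equation}
and $\Pi u\to F^0(p^\pm)$ weak-$*$ in $L^\infty$ as $\eps\to0$.
\end{theorem}

The core of the proof is the following linear estimate.

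\begin{theorem}\label{lin}
Under the same assumptions there is an integer $N\ge1$, depending only on
the admissible solution, with the following property. For every composite
function $u_a$ and all sufficiently small $\eps$, the operator
$P=\cN'(u_a;\eps\p_X)$ satisfies
\[
\sup_{[0,T]\times\R^d}|v|\le C\eps^{-N}\sup_{[0,T]\times\R^d}|Pv|
\]
for bounded $v$ with $v|_{t=0}=0$.
\end{theorem}

\subsection{Discussion and open problems}

In the absence of a front, Theorem \ref{main} requires only smoothness
and the transversality, hyperbolicity and spectral conditions of
\cite{JZ}, and it covers the three cases mentioned above as open in
\cite{MZ3}. With a front, it is the counterpart for periodic waves of the
small viscosity theorems \cite{GX,R,GMWZ1,GMWZ2} for classical shocks.

Like \cite{JZ,GMWZ1,GMWZ2}, the theorem takes the spectral conditions and
the limiting solution as given. Checking the conditions for a particular
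system is a separate problem. Stable waves of conservation laws have been
found numerically in \cite{BJZ}, and weak sinks of general reaction
diffusion systems are shown to exist and to be spectrally stable in
\cite{DSSS}.

\begin{remark}
The conditions can be checked by hand in the following model, with $r=0$.
Let $u=e^{a+i\Theta}\in\C$, where (for $\eps=1$) $a_t=\Delta a-a$ and
$\Theta_t=\Delta\Theta-\frac12|\nabla\Theta|^2$. The waves
$e^{iK\cdot X}$ satisfy (H2)--(H3) and (D1)--(D3), by Fourier transform.
Any two with $\beta:=(K_d^--K_d^+)/4>0$ are joined by a sink
$\Theta=K'\cdot X'+\vartheta(z)$, where
$\vartheta''=\frac12(\vartheta'-K_d^+)(\vartheta'-K_d^-)$. If $K'\ne0$,
energy estimates with weight $\cosh^\nu(\beta z)$, $0\le\nu\ll1$, give
(S2)--(S3) with $\ell=0$.
\end{remark}

Several ingredients are borrowed. Matched expansions for shock layers go
back to \cite{GX}, and the gluing of frozen solution operators was used
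for one-dimensional layers in \cite{GR,R}. Symmetrizers for viscous
perturbations of Kreiss' problem are due to \cite{MZ1}. We deduce the one
we need from the inviscid symmetrizer, by a compensation argument like
that of \cite{ShK}. The lattice condition in Lemma \ref{frozen} is that
of Strang and Fix \cite{SF}.

Our exponent $N$ is not sharp, whereas the estimate of \cite{MZ3} is
sharp in its setting. It would be interesting to find the optimal loss,
which governs how well the data must be prepared. Other open problems are
the formation and interaction of defects, and the cases excluded by (S1),
such as contact defects.

\section{Reduction to modulation equations}\label{s:red}

Constants below are uniform over the compact sets of Definition
\ref{adm}. They may depend on $u_a$ and on the number of derivatives
taken. The exponents $N_0$, $N_1$, $N$ do not. We shrink the time
neighborhood of $[0,T]$ finitely often without comment.

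\subsection{Cell problems}

By \emph{spatial derivatives} we mean the last $d$ components of
$(K'\p_\theta-s\p_z+i\zeta',\p_z)$.

\begin{lemma}\label{cell}
(a) The map in (H2) has a right inverse $\sR(p)$ on smooth functions with
$\Pi\av R=0$, depending smoothly on $p$.

(b) If $\gamma,\Lambda\ge0$ and $\Lambda+\dist(\zeta',\Z K')$ is large,
then $\sL(\zeta')+\Lambda$ is invertible on $L^2$, with or without the
weight $e^{b\av z}$. The inverse and its first spatial derivatives are
uniformly bounded. For bounded $\zeta'$ the inverse maps $H^k$ to
$H^{k+1}$, $k\ge-1$, and depends continuously in norm on $\zeta'$ and on
the defect. The same holds for $\cL(\zeta)$.

(c) Near each point of $\Sigma$ there are
$\psi_1,\dots,\psi_\ell\in C_c^\infty(\R\times\T)$ such that
$(W,a)\mapsto\sL W-a\cdot\psi$ is an isomorphism from $\cY\times\C^\ell$
to $\cY$, with inverse smooth in $X'$.
\end{lemma}

\begin{proof}
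For (a), take the solution of least norm in $H^2\times\C^{1+d}$ and use
elliptic regularity.

For (b), consider the mode $e^{i(j\theta+\xi z)}$, and let $i\Xi$ be the
symbol of the spatial derivatives. The constant-coefficient part of the
operator has symbol $\Lambda+i(\zeta_0+jK_0'-s_0\xi)+B|\Xi|^2$. By (H1),
its inverse is $O((\Lambda+|\zeta'+jK'|+|\Xi|^2)^{-1})$ in the stated
range. The remaining terms contain at most one spatial derivative, so a
Neumann series gives the inverse. Since $K'\ne0$, the symbol controls
$|j|+\xi^2$ for bounded $\zeta'$, and the gain of a derivative follows by
bootstrapping. Continuity follows from the resolvent identity and the
cases $k=-1,0$.

For (c), choose $\psi_i$ spanning a complement of the range. The map is
then bijective onto $e^{-b\av z}L^2$, and by (b) it remains so for nearby
$X'$. Apply the bound $\|e^{b\av z}W\|\le C\|e^{b\av z}\sL W\|$ to $W$
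times bounded approximations of $\av z^k$. By induction on $k$, and by
(b), data in $\cY$ give $W\in\cY$. Smoothness in $X'$ follows by
differentiating the equation.
\end{proof}

We shall use repeatedly the identity, with commuting factors,
\begin{equation}\label{smoothing}
A^{-1}=\sum_{i=0}^{k-1}\Lambda^i(A+\Lambda)^{-i-1}
+A^{-1}\Lambda^k(A+\Lambda)^{-k}.
\end{equation}
For the operators in (b), at bounded frequency, it shows that the norms
of $A^{-1}$ from $H^k$ to $L^2$, from $L^2$ to $L^2$, and from $H^k$ to
$H^k$ are comparable up to additive constants.

\subsection{The reduced problem}

Fix a composite function $u_a$. We work in small charts of two kinds. In
a \emph{front chart} the normal coordinate is $y=x_d-\sigma^\eps(X')$. In
an \emph{interior chart} it is $y=x_d-s\cdot X'$, with $s$ constant and
noncharacteristic. Such $s$ exists because $\cD(1,0)\ne0$.

We write the arguments for a front chart. In an interior chart the layer
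terms are exponentially small, there is one outer region, with $y\in\R$,
and there is no boundary condition. Let $P^\pm$ be the linearizations
about the two outer functions in \eqref{comp}.

A \emph{slow source} is a triple $G=(G^+,G^-,G^0)$. Here
$G^\pm(X,\theta)$ is defined for $\pm y\ge0$, and $G^0(X')\in\cY$. It
represents the function
\[
G^\sharp=\sum_\pm\chi_\pm(z)\,G^\pm(X,\Psi^{\pm,\eps}/\eps)
+G^0(X',z,\Psi^{0,\eps}/\eps).
\]
For $\eps\le\kappa\le1$ we use the norms
\[
|h|_k=\sum_{|\beta|\le k}\sup|(\eps\p_X)^\beta h|,\qquad
\sn a=\sum_{|\beta|\le k}\sup\big|(\eps\kappa^{-1}\p_X)^\beta a\big| .
\]
In $\sn\cdot$, profiles are measured in the $k$th seminorm of
$C^\infty(\T)$ or $\cY$. We suppress $k$ from this notation. An
inequality means that, for any number of derivatives on the left, it
holds with sufficiently many on the right.

We say that an expression has \emph{weight $j$} if it is a linear
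combination of
\[
\p'^\beta\Phi\ \ (|\beta|\le j+1),\qquad \p'^\beta q\ \ (|\beta|\le j),
\qquad \p_X^\beta G\ \ (|\beta|\le j-1).
\]
The coefficients are smooth in $X$ and independent of $\eps$. They may be
functions of the fast variables or, when acting on $G$, continuous linear
operators in those variables. The \emph{principal part} consists of the
terms of top order in $\Phi$ and $q$.

\begin{proposition}\label{reduction}
In each chart there are tangential differential operators $\cH_{j+1}$,
$\cB_j$ acting on $c=(\Phi^\pm,q^\pm)$, and operators $\cJ_j$, $\cJ_j'$
acting on $G$, $j\ge0$, with the following properties.

(i) The $\Phi$ and $q$ components of $\cH_{j+1}c+\cJ_jG$ have weights $j$
and $j+1$. The $\C^\ell$-valued expression $\cB_jc+\cJ'_jG$ has weight
$j$.

(ii) The principal symbols $H_{j+1}(\zeta')$ and $\Gamma_j(\zeta')$ of
$\cH_{j+1}$ and $\cB_j$ at a point are the full symbols obtained for the
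planar wave or defect frozen at that point. For $j=0$ they are the
symbols of Section \ref{intro}.

(iii) Given $m$ and smooth $c$, $G$, define $e$, $e'$ by
\begin{equation}\label{red}
\p_yc=\sum_{j=0}^m\eps^j(\cH_{j+1}c+\cJ_jG)+e,\qquad
\sum_{j=0}^m\eps^j(\cB_jc+\cJ'_jG)\big|_{y=0}=e'.
\end{equation}
Then there is a function $v$, depending linearly on $(c,G)$ and locally
in $X'$, with
\begin{equation}\label{rederr}
|v|_2\le C\eps^{-1}\sn{c,G},\qquad
|Pv-\eps G^\sharp|_0\le C\eps^{-1}\big(\kappa^m\sn{c,G}+\sn{e,e'}\big).
\end{equation}

(iv) Suppose that $u_a$ is planar, and that $c$, $G$ depend on $X'$ only
through a factor $e^{i\zeta'\cdot X'}$, $|\zeta'|\le2$. After this factor
is removed, \eqref{rederr} holds with $\kappa=\eps$. It also holds with
$L^2$ norms in $z$ on the left and in $y$ on the right, at the cost of a
further factor $\eps^{-1/2}$.
\end{proposition}

\begin{proof}
We compute with formal series whose $\eps^j$ coefficient has weight $j$.
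Normal derivatives of $c$ are eliminated by a rule
\begin{equation}\label{rule}
\p_y\Phi=\sum_{j\ge0}\eps^j\phi_j,\qquad \p_yq=\sum_{j\ge0}\eps^jY_j,
\end{equation}
where $\phi_j$ and $Y_j$, of weights $j$ and $j+1$, are to be found.
Under any such rule, $\eps\p_y$ and $\eps\p'$ are commuting derivations
that preserve the class of series and raise the order by one.

\emph{Outer expansion.} We drop the index $\pm$, and let $P$ act on
profiles through $\eps\p\to\eps\p+\nabla\Psi^\eps\p_\theta$. We seek
\[
v=\eps^{-1}\Phi\,U_\theta+\sum_{j\ge0}\eps^jV_j .
\]
Since $\Pi g=0$, we have the identity
\begin{equation}\label{cons}
\Pi\av{Pv}=\eps\big(\p'\cdot\cF'[v]+\p_y\cF^y[v]\big),
\end{equation}
where $\cF[v]$ is $\Pi\av{df(U^\eps)v}$ plus a linear combination of the
terms $\eps\p_\mu\Pi\av{Bv}$. Because $\av{df(U)U_\theta}=0$ and
$\av{U_\theta}=0$, the series $\cF[v]=\sum\eps^j\cF_j$ starts at order
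zero. So does $Pv$, because $\cL U_\theta=0$. We require
\[
Pv=\eps G,\qquad \cF^y[v]=q,\qquad
Y_j=-\p'\cdot\cF'_j+\delta_{j0}\Pi\av G .
\]
At order $j$ the first two requirements read
\begin{equation}\label{cellj}
\cL V_j+\cN_K\dot K_j=R_j,\qquad \Pi\av{df^y(U)V_j}=r_j .
\end{equation}
Here $\dot K_j$ has tangential part $\delta_{j0}\nabla'\Phi$ and normal
part $\phi_j$. The right sides have weight $j$, and are determined by
$V_i$, $\phi_i$, $Y_i$ with $i<j$.

By \eqref{cons} and the choice of $Y_{j-1}$, we have $\Pi\av{R_j}=0$.
Hence
\[
(V_j,\dot K_j)=\sR R_j+(dU\dot p,\,dK\dot p)
\]
solves the first equation of \eqref{cellj} for every $\dot p$. By
\eqref{nonchar}, exactly one $\dot p$ gives the prescribed tangential
part of $\dot K_j$ and the second equation. This determines $V_j$ and
$\phi_j$, and then $Y_j$. We define
$\cH_{j+1}c+\cJ_jG:=(\phi_j,Y_j)$.

For $j=0$, the terms $R_0$ and $r_0-q$ are multiples of the
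undifferentiated $\Phi$. So the principal part is $V_0=dU\dot p$, with
$dK\dot p=(\nabla'\Phi,\phi_0)$ and $dF^y\dot p=q$. This is \eqref{H1}.

\emph{Inner expansion.} In the variables $(X',z,\theta)$, the outer
profile $v^\pm$ is evaluated at $y=\eps z$ and at phase
\[
\theta+\eps^{-1}\big(\Psi^{\pm,\eps}(X',\eps z)-\Psi^{0,\eps}(X')\big)
=\theta+K_d^\pm z+O(\eps\av z^2).
\]
Expand in $\eps$, using \eqref{rule}. The coefficients have the correct
weights and grow polynomially in $z$. On the support of $\chi_\pm$, the
coefficients of $P-P^\pm$ lie in $\cY$. Therefore
$\sum_\pm(P\chi_\pm-\chi_\pm P^\pm)v^\pm$ is a series with coefficients
in $\cY$. We seek $W_j\in\cY$ and $a_j\in\C^\ell$ of weight $j$ such that
\begin{equation}\label{inner}
\sum_\pm(P\chi_\pm-\chi_\pm P^\pm)v^\pm+P\sum_{j\ge-1}\eps^jW_j
=\eps G^0+\sum_{j\ge0}\eps^ja_j\cdot\psi .
\end{equation}

Define $\alpha,\beta$ by $\alpha+K_d^\pm\beta=\Phi^\pm|_{y=0}$, which is
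possible by (S1), and set
\[
W_{-1}=\alpha\,\sU_\theta+\beta\,\sU_z
-\sum_\pm\chi_\pm\Phi^\pm|_{y=0}\,U_\theta(p^\pm,\theta+K_d^\pm z)\in\cY .
\]
This solves \eqref{inner} at order $-1$, since
$\sL\sU_\theta=\sL\sU_z=0$. At order $j\ge0$, equation \eqref{inner}
prescribes $\sL W_j-a_j\cdot\psi$ as a known element of $\cY$ of weight
$j$. Lemma \ref{cell}(c) then determines $(W_j,a_j)$. We define
$\cB_jc+\cJ_j'G:=a_j$. This proves (i).

A derivative that falls on a coefficient, or an $\eps$-correction to a
coefficient, raises the weight without adding a derivative of $c$. So the
principal parts are those of the frozen problem.

To identify $\Gamma_0$, take frozen coefficients, $G=0$, affine
$\Phi^\pm$ and constant $q^\pm$. Through order zero the inner expansion
of $v$ is
\[
\eps^{-1}(\alpha\,\sU_\theta+\beta\,\sU_z)
+\sum_\pm\chi_\pm\big(dU\dot p^\pm+z\,dK_d\dot p^\pm\,U_\theta\big)+W_0 .
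\]
Up to a constant translation, this is the variation of
$\sU((x_d-s\cdot X')/\eps,K'\cdot X'/\eps)$ with $\dot K'=\nabla'\alpha$,
$\dot s=-\nabla'\beta$ and $\dot W=W_0$. These variations satisfy
\eqref{match}. Applying $P$ gives the variation of $\cG$, so $a_0$ is its
class in $\operatorname{coker}\sL$. This proves (ii).

\emph{Remainders.} Let $v$ be $\sum\chi_\pm v^\pm+\sum\eps^jW_j$, with
all series truncated after order $m$ and evaluated on the given $c$, $G$.
Each use of \eqref{rule} now produces a term containing $e$, and the last
sum in \eqref{inner} produces $e'$. All other terms of order at most $m$
cancel.

What remains, including the Taylor remainders, is a finite sum of terms
of two kinds. The first is $\eps^j$, $j>m$, times derivatives of $(c,G)$
of order at most $j+1$. The second is $\eps^j$, $j\ge0$, times
derivatives of $(e,e')$ of order at most $j$. The coefficients are
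bounded, since powers of $z$ occur only in products with elements of
$\cY$. This gives (iii).

For (iv), note that the outer terms are local in $y$. The layer terms
involve suprema in $y$, which are controlled by Sobolev embedding.
\end{proof}

\section{Spectral preparation}\label{s:spec}

We first extract from (D1)--(D3) a crude resolvent bound and the sign of
the effective viscosity.

\begin{lemma}\label{wave}
(a) For $\gamma\ge0$,
$\|\cL(\zeta)^{-1}\|\le C(1+\dist(\zeta,\Z K)^{-2(r+1)^2})$.

(b) Let $|\zeta'|=1$ and $\gamma=0$, and let $i\xi$ be an imaginary
eigenvalue of $H_1(\zeta')$ for a single wave. Its right and left
eigenvectors $w$, $\tilde w$ are unique up to multiples, and for some
real $\lambda_2<0$,
\begin{equation}\label{visc}
\tilde w^*H_2w=-\lambda_2\,\tilde w^*(\p_\gamma H_1)w .
\end{equation}
\end{lemma}

\begin{proof}
(a) By (D1), Lemma \ref{cell}(b), periodicity and compactness, we need
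only consider small $\zeta$. By (D3), $L_\xi$ has $r+1$ small eigenvalues
$\lambda_j=O(|\xi|^{1/(r+1)})$. Cramer's rule on their total eigenspace
gives, for all small complex $\lambda$,
\begin{equation}\label{cramer}
\|(\lambda-L_\xi)^{-1}\|\le C\big(\min_j|\lambda-\lambda_j|\big)^{-r-1}.
\end{equation}
If $|\lambda|\ge C|\xi|^{1/(r+1)}$ with $C$ large, then
$|\lambda-\lambda_j|\ge c|\zeta|$. Otherwise, for $\gamma\ge0$, (D2)
gives $|\lambda-\lambda_j|\ge c|\xi|^2\ge c|\zeta|^{2r+2}$.

(b) The covector $(\zeta'-s\xi,\xi)$ is a nonzero root of $\cD$. By (H3),
its spatial part $\Xi$ is nonzero, and
\begin{equation}\label{simple}
\p_\lambda\det(i\xi-H_1)\ne0 .
\end{equation}
So $i\xi-H_1$ has corank one. Take $m=3r+4$. Keeping the spatial
frequencies fixed, solve
\[
\det\Big(i\xi-\sum_{j=0}^m\eps^jH_{j+1}\Big)=0
\]
for $\lambda(\eps)=i\tau+\eps\lambda_2+O(\eps^2)$. The $\eps^j$
coefficient of this determinant is a real polynomial in $(i\zeta',i\xi)$,
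homogeneous of degree $r+1+j$. Hence $\lambda_2$ is real. There is a
smooth unit null vector $w(\eps)=(\Phi,q)$. Differentiating its equation
at $\eps=0$ gives \eqref{visc}.

Apply the outer part of Proposition \ref{reduction} to the corresponding
exponential solution, with $G=0$. This gives $v\in L^2(\T)$ with
$(\tilde\lambda-L_{\eps\Xi})v=O(\eps^{m-1})$, where
$\tilde\lambda=\eps(\lambda(\eps)-is_0\xi)$. We have
$\|v\|\ge c\eps^{-1}|\Phi|-C$. We also have $C\|v\|\ge|q|-C\eps$, because
$\cF^y[v]=q+O(\eps)$. Hence $\|v\|$ is bounded below.

By \eqref{cramer}, $\tilde\lambda$ lies within $O(\eps^3)$ of the
spectrum of $L_{\eps\Xi}$. Since
$\Re\tilde\lambda=\eps^2\lambda_2+O(\eps^3)$, condition (D2) gives
$\lambda_2\le-c|\Xi|^2$.
\end{proof}

In a front chart we now reflect $y$ on the minus side, so that
$H_j=\operatorname{diag}(H_j^+,-H_j^-)$ on $y\ge0$. We use the following
form of Kreiss' theorem; see \cite{Kr,MO,Ma}, \cite[Ch.~7]{CP} and
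\cite[\S3]{MZ2}. For a matrix, $\Re A=\frac12(A+A^*)$.

\begin{proposition}[\cite{Kr,MO}]\label{kreiss}
Let the matrix $H$ depend smoothly on parameters and on $\zeta'$ in
$\{|\zeta'|=1,\ \gamma\ge0\}$, and have no imaginary eigenvalues for
$\gamma>0$. Assume block structure: near each point with $\gamma=0$, $H$
is smoothly conjugate to a direct sum of blocks, each of which either has
no imaginary eigenvalue or has the form $iQ$, where $Q$ is real for
$\gamma=0$, $Q$ is a single Jordan block at the point, and the lower left
entry of $\p_\gamma Q$ is not real. Then, locally in the parameters,
there is a smooth Hermitian $S$ with $\Re(SH)\ge c\gamma$, $c>0$.

If a smooth boundary matrix $\Gamma$ satisfies the uniform Lopatinski
condition, then $S$ can be chosen so that also $S+C\Gamma^*\Gamma\ge c$.
The construction is made block by block, so $S$ is a direct sum if $H$ is
a direct sum of such matrices.
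\end{proposition}

\begin{lemma}\label{symm}
For $|\zeta'|=1$, $\gamma\ge0$, there are smooth Hermitian matrices $S$,
$S_1$ such that, for small $\rho\ge0$, $S_\rho:=S+\rho S_1$ satisfies
\begin{equation}\label{symmest}
\Re\big(S_\rho(H_1+\rho H_2)\big)\ge c(\gamma+\rho),\qquad
S_\rho+C\Gamma_0^*\Gamma_0\ge c .
\end{equation}
\end{lemma}

\begin{proof}
We check the hypotheses of Proposition \ref{kreiss} on each side. By (H3)
there is no imaginary eigenvalue for $\gamma>0$. At $\gamma=0$, an
imaginary eigenvalue $i\xi_0$ has a single eigenvector. So the
corresponding block of $-iH_1-\xi_0$ is smoothly conjugate to the
companion matrix of its characteristic polynomial.

That polynomial is the factor of $\cD$ containing the roots near $\xi_0$,
and so it is real for $\gamma=0$. Its constant term is, up to sign, the
lower left entry. By \eqref{simple} and $\p_\gamma=-i\p_\tau$, the
$\gamma$-derivative of this term is imaginary and nonzero. Thus we obtain
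a block diagonal $S$, and it remains to find $S_1$ on each side.

Let $\gamma=0$ and $H_1w=i\xi w$, with $\xi$ real and $w\ne0$. The matrix
$\Re(SH_1)$ is nonnegative and $w^*\Re(SH_1)w=0$, so $\Re(SH_1)w=0$. This
says that $\tilde w=Sw$ is a left eigenvector. Differentiating
$w^*\Re(SH_1)w\ge c\gamma|w|^2$ at $\gamma=0$ gives
$\Re\,\tilde w^*(\p_\gamma H_1)w>0$. By \eqref{visc}, therefore,
\begin{equation}\label{pos}
w^*\Re(SH_2)w>0 .
\end{equation}

We claim that $A:=\Re(SH_2)+\Re(S_1H_1)$ is positive definite for some
Hermitian $S_1$. If not, separation of convex sets gives a nonzero
$Q\ge0$ with
\[
H_1Q+QH_1^*=0,\qquad \operatorname{tr}\big(Q\Re(SH_2)\big)\le0 .
\]
The range of $Q$ is then invariant under $H_1$, and
$Q^{-1/2}H_1Q^{1/2}$ is skew-Hermitian on it. Diagonalizing, we find
$Q=\sum w_jw_j^*$, where the $w_j$ are eigenvectors of $H_1$ with
imaginary eigenvalues. This contradicts \eqref{pos}.

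The condition $A>0$ is open, and convex in $S_1$. A partition of unity
therefore gives a smooth $S_1$ with $A\ge c-C\gamma$. The left side of
the first inequality in \eqref{symmest} is then at least
$c\gamma+\rho(c-C\gamma)-C\rho^2$. The second inequality persists for
small $\rho$.
\end{proof}

\begin{lemma}\label{defres}
There is $N_0=N_0(r)$ such that, for $\gamma\ge0$,
\[
\|\sL(\zeta')^{-1}\|_{L^2\to L^2}\le C\big(1+\dist(\zeta',\Z K')^{-N_0}\big).
\]
\end{lemma}

\begin{proof}
By (S3) and Lemma \ref{cell}(b), we need only consider small
$\eps:=|\zeta'|>0$. Let $\sL^\pm$ be the limiting operators of
$\sL(\zeta')$ at $z=\pm\infty$. The shear $\theta\to\theta+K_d^\pm z$ and
the Fourier transform in $z$ convert them to
$\cL^\pm(\zeta'-s\xi,\xi)$, $\xi\in\R$. These frequencies are at distance
at least $c\eps$ from $\Z K^\pm$. By Lemma \ref{wave}(a) and
\eqref{smoothing}, $(\sL^\pm)^{-1}=O(\eps^{-N'})$ on every $H^k$, where
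$N'=2(r+1)^2$.

Given $h\in H^k$, write
\[
\sL(\zeta')\sum_\pm\chi_\pm(\sL^\pm)^{-1}h=h-h^0 .
\]
Any given seminorm of $h^0$ in $\cY$ is at most
$C\eps^{-N'}\|h\|_{H^k}$, for $k$ large. Apply Proposition
\ref{reduction} to the planar defect, with $G^\pm=0$ and
$G^0=e^{i\hat\zeta'\cdot X'}h^0$, where $\hat\zeta'=\zeta'/\eps$. For
$e=e'=0$, problem \eqref{red} is an ODE
\[
\p_yc=\big(H_1+\eps H_2+O(\eps^2)\big)(\hat\zeta')\,c,
\]
with boundary matrix $\Gamma_0(\hat\zeta')+O(\eps)$.

By \eqref{symmest} with $\rho=\eps$, the matrix of this ODE has no
imaginary eigenvalue when $\hat\gamma+\eps>0$. By continuity and (S4),
its stable subspace has dimension $\ell$. Integrating
$\p_y(c^*S_\eps c)$ along a decaying solution gives
\[
\eps\|c\|_{L^2(y)}^2+|c(0)|^2\le C\,|(\Gamma_0+O(\eps))c(0)|^2 .
\]
So the boundary value problem is solvable, and all derivatives of $c$ are
$O(\eps^{-1/2})$ in $L^2$ relative to the data.

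Take $m=N'+4$, use Proposition \ref{reduction}(iv), and divide by $\eps$.
We obtain a function $v$ with
\[
\|v\|\le C\eps^{-N'-3}\|h\|_{H^k},\qquad
\|\sL(\zeta')v-h^0\|\le C\eps\|h\|_{H^k}.
\]
By \eqref{smoothing}, it follows that
$\|\sL(\zeta')^{-1}\|\le C\eps^{-N'-3}+C\eps\|\sL(\zeta')^{-1}\|$. This
gives the result with $N_0=N'+3$.
\end{proof}

\section{Linearized stability estimates}\label{s:lin}

We solve $Pv=h$ in two steps. Frozen-coefficient solutions remove all of
$h$ except a slow source, and the reduced problem removes the slow
source. Both steps respect causality.

\subsection{High-frequency bounds}

In the next lemma $\eps=1$, and $P_0$ is the linearization about a planar
wave or defect. For a wave, let $Z=X$, $d_*=d+1$, $K_*=K$, and omit the
variable $z$. For a defect, let $Z=X'$, $d_*=d$, $K_*=K'$. Thus the
coefficients of $P_0$ depend on $(z,K_*\cdot Z)$. We write $\|h\|_\cY$
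for $\sum_{|\beta|\le k}\sup e^{b\av z}\av z^k|\p^\beta h|$, with the
same convention on $k$ as before.

\begin{lemma}\label{frozen}
There is $N_1=N_1(d,r)\ge2$ with the following property. Let $\kappa$ be
small, and let $h(Z,z)$ be supported in $\{|Z|\le C_0,\ t\ge t_0\}$. Then
\[
h=P_0u+G(Z,z,K_*\cdot Z),
\]
where $u=0$ for $t<t_0$, $G(Z,z,\theta)$ is supported in
$\{|Z|\le C/\kappa,\ t\ge3/\kappa\}$, and, for all $\beta$,
\[
|\p^\beta u|\le C\kappa^{-N_1}\av{Z,z}^{-d-4}\|h\|_\cY,\qquad
\|\p_Z^\beta G(Z,\cdot)\|_\cY\le C\kappa^{d_*+|\beta|}\|h\|_\cY .
\]
\end{lemma}

\begin{proof}
We use the Bloch transform
\[
\check h(\zeta;z,\theta)=\sum_{j\in\Z}\hat h(\zeta+jK_*,z)e^{ij\theta}.
\]
Up to a constant it is an $L^2$ isometry, with $\zeta$ ranging over
$\R^{d_*}/\Z K_*$. It converts $Z$ to $i\p_\zeta$, and $P_0$ to
$\cL(\zeta)$ or $\sL(\zeta)$, whose inverse we call $R(\zeta)$. Put
$A=d+4$ and $J=N_0(A+1)+A+1$.

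\emph{Choice of $G$.} Take $\varphi\in C_c^\infty(\{4<t<5\})$ with
$\hat\varphi=1+O(|\zeta|^J)$. Let
\[
\hat\nu(\zeta)=\Big(\frac{\sin\pi a\cdot\zeta}{\pi a\cdot\zeta}\Big)^J,
\qquad a=K_*/|K_*|^2 .
\]
This is the Fourier transform of a compactly supported measure, and it
vanishes to order $J$ at the nonzero points of $\Z K_*$. Let
$\mathcal T(\zeta;z,\theta)$ be the Taylor polynomial of
$\check h/\hat\nu$ at $\zeta=0$, of degree $J-1$. Define $G$ by its
Fourier transform in $Z$:
\[
\hat G=\hat\varphi(\zeta/\kappa)\,\hat\nu(\zeta)\,\mathcal T(\zeta;z,\theta).
\]
The support property and the bounds on $G$ are immediate.

The Bloch transform of $G(Z,z,K_*\cdot Z)$ is
$\sum_je^{ij\theta}\hat G(\zeta+jK_*,z,\theta)$. The terms with $j\ne0$
vanish to order $J$ at $\zeta=0$, and the term $j=0$ agrees with
$\check h$ to that order. Hence the Bloch transform of
$h_1:=h-G(Z,z,K_*\cdot Z)$ vanishes to order $J$ on $\Z K_*$.

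\emph{Estimate of $u$.} Let $u$ be the solution of $P_0u=h_1$ that
vanishes for $t<t_0$. It grows at most exponentially in $L^2$, so
$\check u=R\check h_1$ for large $\gamma$. The right side is holomorphic
in $\gamma>0$. By Lemmas \ref{wave} and \ref{defres} and the vanishing of
$\check h_1$, its $L^2$ norms stay bounded as $\gamma\to0$. By the
Paley--Wiener theorem, $u\in L^2$, and $\check u=R\check h_1$ also for
$\gamma=0$.

The $\zeta$-derivatives of the Bloch operator, and its commutators with
$z$, contain at most one spatial derivative. By Lemma \ref{cell}(b), such
an operator composed with $R$ has norm at most $C(1+\|R\|)$. Hence, for
$j+|\beta|\le A$,
\[
\|z^j\p_\zeta^\beta(R\check h_1)\|\le
C\big(1+\dist(\zeta,\Z K_*)^{-N_0}\big)^{A+1}
\sum_{|\beta'|\le A}\|\av z^A\p_\zeta^{\beta'}\check h_1\| .
\]
Near $\zeta=0$, Taylor's formula bounds the right side by
$C|\zeta|\sup\|\av z^A\nabla_\zeta^J\check h_1\|$. Plancherel's identity
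and Sobolev embedding in $\zeta$ now give
\[
\|\av{Z,z}^Au\|_{L^2}\le C\|\av{Z,z}^{N_1}h_1\|_{L^2}
\le C\kappa^{-N_1}\|h\|_\cY,\qquad N_1:=J+A+d+1 .
\]
Interior parabolic estimates on unit cylinders give the pointwise bounds,
with no further loss in $\kappa$.
\end{proof}

From now on we fix
\[
\kappa=\eps^\delta,\qquad \delta=\frac1{4N_1}.
\]

\begin{proposition}\label{HF}
Let $h$ be smooth and vanish for $t<t_0$. Then
$h=Pv^{II}+G^\sharp+e^{II}$, where $v^{II}$ vanishes for $t<t_0$, the
slow source $G$ vanishes for $t<t_0+2\eps/\kappa$, and, for $k$ large,
\[
|v^{II}|_2+\sn G\le C\eps^{-1/2}|h|_k,\qquad
|e^{II}|_0\le C\eps^{1/2}|h|_k .
\]
\end{proposition}

\begin{proof}
Normalize $|h|_k=1$. We use the global coordinates $(X',y)$,
$y=x_d-\sigma^\eps$, divided by $\eps$.

On $y\ge0$, split $h=\sum h_\alpha$ by a partition of unity of unit size,
centered at lattice points $Z_\alpha$ of the closed half-space. Let
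$P_\alpha$ be the linearization about the planar wave whose parameters,
slope and phase are frozen at $Z_\alpha$. The phase
$\Psi^{+,\eps}/\eps$ differs from the frozen affine phase by
$O(\eps\av{Z-Z_\alpha}^2)$, and the coefficients of $P^+-P_\alpha$ obey
the same bound.

Apply Lemma \ref{frozen} to each $h_\alpha$, and sum to obtain
$u^+=\sum u_\alpha$ and $G^+=\sum G_\alpha$. Then
$|u^+|_j\le C_j\kappa^{-N_1}$. Also $\sn{G^+}\le C$, since only
$O(\kappa^{-d_*})$ of the $G_\alpha$ overlap. Freezing the coefficients
causes an error of at most
\[
C\eps\kappa^{-N_1}\sum_\alpha\av{Z-Z_\alpha}^{-d-2}\le C\eps\kappa^{-N_1}.
\]
Replacing the frozen phase by the true one in the $G_\alpha$ causes an
error $O(\eps\kappa^{-2})$.

Doing the same on $y\le0$, we obtain
\[
P\sum_\pm\chi_\pm u^\pm
=h-h^0-\sum_\pm\chi_\pm G^\pm(X,\Psi^{\pm,\eps}/\eps)+O(\eps\kappa^{-N_1}),
\]
where
\[
h^0:=(1-\chi_+-\chi_-)h-\sum_\pm(P\chi_\pm-\chi_\pm P^\pm)u^\pm .
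\]
The function $h^0$ vanishes for $t<t_0$, and
$\|h^0\|_\cY\le C\kappa^{-N_1}$.

Split $h^0$ by a unit partition of unity in the tangential variables
$Z'$, and repeat the argument with frozen defects. Their coefficients
differ from those of $P$ by $O(\eps\av{Z'-Z'_\alpha,z}^2)$. This gives
\[
h^0=Pu^0+G^0(X',z,\Psi^{0,\eps}/\eps)+O(\eps\kappa^{-2N_1}),
\]
with $|u^0|_2\le C\kappa^{-2N_1}$ and $\sn{G^0}\le C\kappa^{-N_1}$. Set
$v^{II}=\sum\chi_\pm u^\pm+u^0$, and recall that
$\kappa^{-2N_1}=\eps^{-1/2}$.
\end{proof}

\subsection{Low-frequency bounds}

Problem \eqref{red} may be ill-posed at frequencies of order $1/\eps$, so
we cut off its higher-order terms there. To keep control of causality we
use an entire multiplier,
\[
\mu(\zeta')=\exp\big(-(L^2\eps^2\,\zeta'\cdot\zeta')^m\big),\qquad
\zeta'\cdot\zeta'=\zeta_0^2+\dots+\zeta_{d-1}^2,
\]
with $L$ large. Extend the coefficients of $\cH_j$ and $\cB_j$ to the
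whole half-space by composing them with a smooth map into the chart,
equal to the identity on a smaller chart. Consider
\begin{equation}\label{reg}
\begin{aligned}
\p_yc-\cH_1c-\eps\cH_2\mu c-\sum_{j=2}^m\eps^j\cH_{j+1}\mu^2c&=h,\\
\Big(\cB_0c+\sum_{j=1}^m\eps^j\cB_j\mu c\Big)\Big|_{y=0}&=h' .
\end{aligned}
\end{equation}

Let $|D'|$ be the multiplier $|\zeta'|$ on $e^{\gamma t}L^2$. Let
$\|c\|_{k,\gamma}$ be the $L^2$ norm of
$e^{-\gamma t}|D'|^k(|D'|\Phi,q)$, and $|c|_{k,\gamma}$ the same norm on
$y=0$. We measure $h$ like $c$, and $h'$ like $q$.

\begin{lemma}\label{wp}
Fix $m$, and then $L$ sufficiently large. For each $k$ there is
$\gamma_k$ such that, for $\eps\ge0$ and
$\gamma_k\le\gamma\le1/(L\eps)$, problem \eqref{reg} has a unique
solution, and
\begin{equation}\label{energy}
\gamma\|c\|_{k,\gamma}^2+|c|_{k,\gamma}^2\le
C\big(\gamma^{-1}\|h\|_{k,\gamma}^2+|h'|_{k,\gamma}^2\big).
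\end{equation}
For compactly supported data the solution is independent of $\gamma$. For
$\eps=0$ it is causal and has finite speed of propagation. These
statements remain true if the nonprincipal terms are changed.
\end{lemma}

\begin{proof}
\emph{A priori estimate.} Put $w=e^{-\gamma t}(|D'|\Phi,q)$ and
$\rho=\eps|\zeta'||\mu|$. For $L\eps\gamma\le1$, $\mu$ is a Schwartz
function of the real part of $L\eps\zeta'$, and
\[
\big|\mu-|\mu|\big|\le CL\eps\gamma\,(1+L\eps|\zeta'|)^{2m}|\mu| .
\]
Consequently, with constants independent of $L\ge1$, we have
$\rho\le C/L$ and
\[
\eps|\zeta'|^2\big|\mu-|\mu|\big|\le C\gamma/L,\qquad
\eps^j|\zeta'|^{j+1}|\mu|^2\le C\rho|\zeta'|/L\quad(j\ge2).
\]
Modulo uniformly bounded operators, $w$ therefore solves a first-order
pseudodifferential system with symbol
\[
H=|\zeta'|\,(H_1+\rho H_2)(\zeta'/|\zeta'|)
+O\big(L^{-1}(\gamma+\rho|\zeta'|)\big).
\]
Modulo operators of norm $O(1/\gamma)$, the boundary symbol is
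$\Gamma_0(\zeta'/|\zeta'|)+O(1/L)$.

In the calculus with parameter $\gamma$, the symbols $H$ and $\rho$ are
bounded in $S^1$ and $S^0$ respectively, uniformly in $\eps$. For $L$
large, Lemma \ref{symm} gives $\Re(S_\rho H)\ge c\gamma$, together with
the boundary inequality. Let $\mathbf S$ be the self-adjoint part of the
operator with symbol $S_\rho$, and integrate $\p_y(\mathbf Sw,w)$ over
$y>0$. Use the sharp G{\aa}rding inequality for systems in the interior,
and G{\aa}rding's inequality on the boundary. The errors are
$O(\|w\|^2+\gamma^{-1}|w(0)|^2)$, and are absorbed for large $\gamma$.
This is \eqref{energy} for $k=0$. Conjugation by $|D'|^k$ changes only
the error terms, so the estimate holds for every $k$.

\emph{Existence.} First let $\eps=0$. The adjoint problem has principal
symbol $-H_1^*$ and boundary space $(\ker\Gamma_0)^\perp$. Our
verification of block structure used only the characteristic polynomial,
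so it applies to $-H_1^*$. The stable subspace of $-H_1^*$ is $E^\perp$,
which by (S4) is uniformly transverse to $(\ker\Gamma_0)^\perp$. So the
adjoint problem satisfies the same estimate. Duality gives a weak
solution, and tangential mollification shows that it satisfies
\eqref{energy}, as in \cite[Ch.~7]{CP}.

For fixed $\eps>0$ the additional terms are bounded operators. The
estimate is uniform when $\mu$ is replaced by $a\mu$, $0\le a\le1$, so
existence follows by the method of continuity.

\emph{Independence of $\gamma$.} Conjugate the problem by
$e^{\lambda t}$. Changing $\lambda$ perturbs it holomorphically by
bounded operators. So the solution $c$, regarded as a distribution, is
holomorphic in $\lambda$. It does not depend on
$\operatorname{Im}\lambda$, and hence it is constant.

\emph{Finite speed.} Let $\eps=0$, and let $\varpi(x)$ be smooth and
bounded with all derivatives. Conjugation by $e^{-\gamma\varpi}$ perturbs
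the interior operator by $O(\gamma|\nabla\varpi|_\infty+1)$, and the
boundary operator by $O(|\nabla\varpi|_\infty+1/\gamma)$. So
\eqref{energy} holds with the weight $e^{-\gamma(t+\varpi)}$ whenever
$|\nabla\varpi|_\infty$ is less than a fixed constant. Letting
$\gamma\to\infty$, we see that $c$ vanishes on $\{t+\varpi<0\}$ if the
data do.
\end{proof}

\begin{proposition}\label{LF}
There is $\varrho>0$, depending only on the admissible solution, with the
following property. Let $G$ be a slow source that vanishes for
$t<t_0+2\eps/\kappa$. On each space-time ball of radius $\varrho$
centered in $[0,T]\times\R^d$ there is $v^I$, vanishing for $t<t_0$, with
\[
|v^I|_2\le C\eps^{-d-4}\sn G,\qquad |Pv^I-G^\sharp|_0\le C\eps\sn G .
\]
\end{proposition}

\begin{proof}
By compactness, for small $\varrho$ each such ball lies well inside a
chart. Cut off $G$ outside a slightly larger ball. Choose $m$ with
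$m\delta\ge d+6$, and solve \eqref{reg} with
\[
h=\sum_{j\le m}\eps^j\cJ_jG,\qquad h'=-\sum_{j\le m}\eps^j\cJ'_jG .
\]

For fixed $\gamma$, the $k$th norm of these data is at most
$C(\kappa/\eps)^{k+1}\sn G$. Estimate \eqref{energy} controls the
tangential derivatives of $c$, and the equation controls the normal ones.
By Sobolev embedding, on bounded time intervals,
\[
\sn c\le C\eps^{-d-2}\sn G .
\]
Since $|1-\mu|+|1-\mu^2|\le C|\eps\zeta'|^{2m}$, the function $c$
satisfies \eqref{red} on the ball with
\[
\sn{e,e'}\le C\kappa^{2m}\eps^{-d-3}\sn G .
\]

Next apply \eqref{energy} with $\gamma=\kappa^{1/2}/\eps$, which is
allowed for small $\eps$. The data vanish for $t<t_0+2\eps/\kappa$.
Hence, for $t\le t_0+\eps/\kappa$, each derivative of $c$ is bounded by a
power of $1/\eps$ times $\exp(-\kappa^{-1/2})\sn G$. We may therefore cut
off $c$ so that it vanishes for $t<t_0$, without affecting the bounds
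above.

Let $v$ be given by Proposition \ref{reduction}(iii), and put
$v^I=v/\eps$. By \eqref{rederr}, $|v^I|_2\le C\eps^{-d-4}\sn G$, and the
error is at most $C\kappa^m\eps^{-d-5}\sn G\le C\eps\sn G$.
\end{proof}

\subsection{Final linearized bounds}

In the variables $X/\eps$, the operator $P$ is uniformly parabolic, with
coefficients bounded in $C^\infty$. So in these variables its Green
function satisfies the classical bounds \cite[Ch.~9]{F}
\begin{equation}\label{gauss}
|\nabla_x^j\mathbf G(t,x;t',x')|\le
C(t-t')^{-(d+j)/2}e^{C(t-t')}e^{-c|x-x'|^2/(t-t')},\qquad j=0,1 .
\end{equation}
For small $\eps$ the constants depend only on the admissible solution.

\begin{proof}[Proof of Theorem \ref{lin}]
Let $I=[t_0,t_0+\tau_0]$, with $\tau_0$ small but independent of $\eps$.
Let $\mathcal K$ be the norm of the causal inverse $P^{-1}$ on
$L^\infty(I\times\R^d)$. It is finite by \eqref{gauss}. We claim that
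\begin{equation}\label{slab}
\mathcal K\le C\eps^{-d-5}+C\eps^{1/2}\mathcal K .
\end{equation}

For large $\Lambda$, the causal operator $(P+\Lambda)^{-1}$ is uniformly
bounded on $L^\infty$. By Schauder estimates, a high enough power of it
maps $L^\infty$ boundedly into the norm $|\cdot|_k$. In view of
\eqref{smoothing}, it thus suffices to estimate $P^{-1}h$ when $h$
vanishes for $t<t_0$ and $|h|_k\le1$, with $k$ as large as we please.

Fix $x_*\in\R^d$. Propositions \ref{HF} and \ref{LF} give
$v=v^I+v^{II}$, vanishing for $t<t_0$, such that on
$I\times\{|x-x_*|\le\varrho/2\}$,
\[
|v|_2\le C\eps^{-d-5},\qquad |Pv-h|\le C\eps^{1/2}.
\]
Let $\chi(x)$ be supported in $|x-x_*|\le\varrho/2$ and equal to one for
$|x-x_*|\le\varrho/4$. Then
\[
P^{-1}h=\chi v+P^{-1}\chi(h-Pv)+P^{-1}\big((1-\chi)h-[P,\chi]v\big).
\]
The second term is at most $C\eps^{1/2}\mathcal K$. The source in the
third term is polynomially bounded, and is supported at distance at least
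$\varrho/4$ from $x_*$. By \eqref{gauss}, its contribution at $x_*$ is at
most a power of $1/\eps$ times
\[
\exp\big((C\tau_0-c\varrho^2/\tau_0)/\eps\big).
\]
This is negligible when $\tau_0$ is a small multiple of $\varrho$. Taking
the supremum over $x_*$ gives \eqref{slab}, and hence
$\mathcal K\le C\eps^{-d-5}$.

Finally, suppose that a solution $v$ has been bounded on $[0,t_1]$. Let
$\chi(t)$ vanish for $t\le t_1-\tau_0/2$ and equal one for $t\ge t_1$.
Apply the bound on $\mathcal K$ to $P(\chi v)=\chi Pv+\eps\chi'v$. This
extends the estimate to $t_1+\tau_0/2$, at the cost of a factor
$C\eps^{-d-5}$. The theorem follows with
$N=(d+5)\lceil2T/\tau_0\rceil$.
\end{proof}

\section{Nonlinear stability}\label{s:nonlin}

\subsection{Approximate solutions}

We first solve the inhomogeneous linearized Whitham problem globally.

\begin{lemma}\label{global}
Consider \eqref{linW} on $\Omega^\pm$ with arbitrary right sides,
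together with an inhomogeneous jump condition of weight zero whose
principal symbol is $\Gamma_0$. Suppose that the coefficients and data
are bounded with all derivatives, and that the data vanish near the
initial time. Then there is a solution with the same properties.
\end{lemma}

\begin{proof}
In a chart, \eqref{nonchar} expresses $\dot p$ in terms of $\nabla'\Phi$,
$q$ and the data. The remaining equations are of the form \eqref{reg}
with $\eps=0$.

Split the data by a uniformly locally finite partition of unity with
small supports. By Lemma \ref{wp}, each piece has a smooth solution. By
finite speed of propagation, this solution is supported in the chart for
a fixed time $\tau_1$, and so extends by zero. The sum of these solutions
solves the problem for time $\tau_1$. Cutting it off in time and
subtracting, we are left with data that start $\tau_1/2$ later. Finitely
many such steps suffice.
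\end{proof}

\begin{proposition}\label{wkb}
For every $M$ there is a composite function $u_a$ with
$\cN(u_a;\eps\p_X)=O(\eps^{M+1})$, uniformly on $[0,T]\times\R^d$.
\end{proposition}

\begin{proof}
Take
\[
U^{\pm,\eps}=\sum_{j\le M}\eps^jU_j^\pm,\qquad
\Psi^{\pm,\eps}=\sum_{j\le M}\eps^j\Psi_j^\pm,\qquad
W^\eps=\sum_{j\le M}\eps^jW_j,
\]
with leading terms given by the admissible solution. Since
$K_d^+\ne K_d^-$, the equation $\Psi^{+,\eps}=\Psi^{-,\eps}$ defines
$\sigma^\eps$ and $\Psi^{0,\eps}$, smoothly in $\eps$. Their Taylor
coefficients satisfy
\begin{equation}\label{sigmaj}
\Psi_j^0-K_d^\pm\sigma_j=\Psi_j^\pm|_\Sigma+\cdots,
\end{equation}
where dots denote terms determined at earlier orders. The equations of
order zero hold by assumption. Let $j\ge1$.

\emph{Outer equations.} At order $j$ the outer equation is
$\cL U_j+\cN_K\nabla\Psi_j=R_j$, with $R_j$ known. The conserved mean of
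the full outer residual is
\[
\eps\sum_\mu\p_\mu\Pi\av{f^\mu(U^\eps)}-\eps^2\Delta_x\Pi\av{BU^\eps}.
\]
Its coefficient of order one vanishes by \eqref{whitham}. At step $j$ we
require that its coefficient of order $j+1$ vanish. By induction this
ensures that $\Pi\av{R_j}=0$. We may therefore set
\[
(U_j,\nabla\Psi_j)=\sR R_j+(dU\dot p,\,dK\dot p).
\]
The second component of this relation, and the condition just imposed on
the mean, form the inhomogeneous system \eqref{linW} for $\Phi=\Psi_j$
and $\dot p$.

\emph{Inner equations.} Let $u^\pm$ be the outer functions in
\eqref{comp}. In the variables $(X',z,\theta)$, the difference
$\cN(u_a)-\sum\chi_\pm\cN(u^\pm)$ is a smooth $\cY$-valued function of
$(\eps,X')$. Its coefficient of order $j$ is affine in the unknowns of
order $j$.

These unknowns enter through variations of the arguments of $\cG$, namely
$\dot s=\nabla'\sigma_j$, $\dot K'=\nabla'\Psi_j^0$, $\dot p^\pm$ and
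$W_j$. They also enter through undifferentiated multiples of $\sigma_j$,
which account for the displacement of the point where the traces are
taken. By \eqref{sigmaj}, $\sigma_j$ is a combination of the
$\Phi^\pm|_\Sigma$ and known terms, and \eqref{match} holds up to terms
of the same kind.

So the coefficient of order $j$ is $\sL W_j$ plus an element of $\cY$
whose class in $\operatorname{coker}\sL$ is $\Gamma_0c+a\Phi+\cdots$,
with $a$ smooth. Setting this class equal to zero gives a jump condition
of the type in Lemma \ref{global}.

Multiply the known terms by a cutoff in time that vanishes near the
initial time and equals one near $[0,T]$. Lemma \ref{global} gives
$(\Psi_j^\pm,U_j^\pm)$, and Lemma \ref{cell}(c) then gives $W_j$. As the
equations are real, we may take real parts. This completes the induction.

The inner residual is now $O(\eps^{M+1})$. The outer residuals vanish
through order $M$ on $\Omega^\pm$, and so their coefficients vanish to
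infinite order at $\Sigma$. Since the support of $\chi_\pm(z)$ lies
within $O(\eps)$ of $\Omega^\pm$, they too contribute $O(\eps^{M+1})$.
\end{proof}

\subsection{Nonlinear iteration}

\begin{proof}[Proof of Theorem \ref{main}]
Take $N$ from Theorem \ref{lin}, let $M>2N$, and take $u_a$ from
Proposition \ref{wkb}. The perturbation $v=u-u_a$ satisfies
\[
Pv=-\cN(u_a;\eps\p_X)+Q(v),\qquad |Q(v)|\le C|v|_*^2
\quad\text{for small }|v|_* .
\]
By standard semilinear parabolic theory, $v$ exists as long as $|v|_*$
remains small. Set $\eta(t)=\sup_{0\le t'\le t}|v(t')|_*$.

On $0\le t\le\eps$, Duhamel's formula gives
$|v|_*\le C(|v(0)|_*+\sup|Pv|)$. For later times, apply Theorem \ref{lin}
to $\chi_+(t/\eps)v$, and recover the gradient by applying \eqref{gauss}
over a time interval of length $\eps$. By causality, this gives
\[
\eta(t)\le C\eps^{-N}\big(\eps^M+\eta(t)^2\big),\qquad t\le T,
\]
as long as $\eta(t)$ is small. Since $M>2N$, continuous induction yields
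$\eta(T)\le2C\eps^{M-N}$ for small $\eps$. This is \eqref{mainest}.

Estimate \eqref{leading} follows from \eqref{comp} and
$\sigma^\eps-\sigma=O(\eps)$. The weak limit follows from \eqref{leading}
by nonstationary phase, since $\nabla_x\Psi^\pm\ne0$.
\end{proof}

\begin{thebibliography}{GMWZ2}

\bibitem[AdR]{AdR} J. Alexopoulos and B. de Rijk,
{\it Nonlinear dynamics of reaction-diffusion wave trains under large and
fully nonlocalized modulations}, arXiv:2508.08637.

\bibitem[BJZ]{BJZ} B. Barker, S. Jung and K. Zumbrun,
{\it Turing patterns in parabolic systems of conservation laws and
numerically observed stability of periodic waves},
Phys. D 367 (2018), 11--18.

\bibitem[BNSZ]{BNSZ} M. Beck, T. Nguyen, B. Sandstede and K. Zumbrun,
{\it Nonlinear stability of source defects in oscillatory media},
arXiv:1802.07676.

\bibitem[CP]{CP} J. Chazarain and A. Piriou,
{\it Introduction to the theory of linear partial differential
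equations}, North-Holland, Amsterdam (1982).

\bibitem[DSSS]{DSSS} A. Doelman, B. Sandstede, A. Scheel and
G. Schneider, {\it The dynamics of modulated wave trains},
Mem. Amer. Math. Soc. 199 (2009), no. 934.

\bibitem[F]{F} A. Friedman,
{\it Partial differential equations of parabolic type},
Prentice-Hall, Englewood Cliffs (1964).

\bibitem[GX]{GX} J. Goodman and Z. Xin,
{\it Viscous limits for piecewise smooth solutions to systems of
conservation laws}, Arch. Ration. Mech. Anal. 121 (1992), 235--265.

\bibitem[GR]{GR} E. Grenier and F. Rousset,
{\it Stability of one-dimensional boundary layers by using Green's
functions}, Comm. Pure Appl. Math. 54 (2001), 1343--1385.

\bibitem[GMWZ1]{GMWZ1} O. Gu\`es, G. M\'etivier, M. Williams and
K. Zumbrun, {\it Existence and stability of multidimensional shock fronts
in the vanishing viscosity limit},
Arch. Ration. Mech. Anal. 175 (2005), 151--244.

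\bibitem[GMWZ2]{GMWZ2} O. Gu\`es, G. M\'etivier, M. Williams and
K. Zumbrun, {\it Navier--Stokes regularization of multidimensional Euler
shocks}, Ann. Sci. \'Ecole Norm. Sup. (4) 39 (2006), 75--175.

\bibitem[HK]{HK} L. N. Howard and N. Kopell,
{\it Slowly varying waves and shock structures in reaction-diffusion
equations}, Stud. Appl. Math. 56 (1977), 95--145.

\bibitem[JNRZ]{JNRZ} M. Johnson, P. Noble, L. M. Rodrigues and
K. Zumbrun, {\it Behavior of periodic solutions of viscous conservation
laws under localized and nonlocalized perturbations},
Invent. Math. 197 (2014), 115--213.

\bibitem[JZ]{JZ} M. Johnson and K. Zumbrun,
{\it Nonlinear stability of periodic traveling wave solutions of systems
of viscous conservation laws in the generic case},
J. Differential Equations 249 (2010), 1213--1240.

\bibitem[Kr]{Kr} H.-O. Kreiss,
{\it Initial boundary value problems for hyperbolic systems},
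Comm. Pure Appl. Math. 23 (1970), 277--298.

\bibitem[Ma]{Ma} A. Majda,
{\it The stability of multidimensional shock fronts},
Mem. Amer. Math. Soc. 41 (1983), no. 275.

\bibitem[MO]{MO} A. Majda and S. Osher,
{\it Initial-boundary value problems for hyperbolic equations with
uniformly characteristic boundary},
Comm. Pure Appl. Math. 28 (1975), 607--675.

\bibitem[MZ1]{MZ1} G. M\'etivier and K. Zumbrun,
{\it Large viscous boundary layers for noncharacteristic nonlinear
hyperbolic problems}, Mem. Amer. Math. Soc. 175 (2005), no. 826.

\bibitem[MZ2]{MZ2} G. M\'etivier and K. Zumbrun,
{\it Hyperbolic boundary value problems for symmetric systems with
variable multiplicities}, J. Differential Equations 211 (2005), 61--134.

\bibitem[MZ3]{MZ3} G. M\'etivier and K. Zumbrun,
{\it Large-amplitude modulation of periodic traveling waves},
Discrete Contin. Dyn. Syst. Ser. S 15 (2022); arXiv:2011.11817.

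\bibitem[NR]{NR} P. Noble and L. M. Rodrigues,
{\it Whitham's equations for modulated roll-waves in shallow flows},
arXiv:1011.2296.

\bibitem[OZ]{OZ} M. Oh and K. Zumbrun,
{\it Low-frequency stability analysis of periodic traveling-wave
solutions of viscous conservation laws in several dimensions},
Z. Anal. Anwend. 25 (2006), 1--21.

\bibitem[RW]{RW} L. M. Rodrigues and A. Wheeler,
{\it Nonlinear stability of two-dimensional periodic waves in parabolic
systems with conservation laws}, arXiv:2508.04023.

\bibitem[R]{R} F. Rousset,
{\it Viscous approximation of strong shocks of systems of conservation
laws}, SIAM J. Math. Anal. 35 (2003), 492--519.

\bibitem[SS]{SS} B. Sandstede and A. Scheel,
{\it Defects in oscillatory media: toward a classification},
SIAM J. Appl. Dyn. Syst. 3 (2004), 1--68.

\bibitem[Se]{Se} D. Serre,
{\it Spectral stability of periodic solutions of viscous conservation
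laws: large wavelength analysis},
Comm. Partial Differential Equations 30 (2005), 259--282.

\bibitem[ShK]{ShK} Y. Shizuta and S. Kawashima,
{\it Systems of equations of hyperbolic-parabolic type with applications
to the discrete Boltzmann equation},
Hokkaido Math. J. 14 (1985), 249--275.

\bibitem[SF]{SF} G. Strang and G. Fix,
{\it A Fourier analysis of the finite element variational method},
in Constructive aspects of functional analysis, Cremonese, Rome (1973).

\bibitem[W]{W} G. B. Whitham,
{\it Linear and nonlinear waves}, Wiley, New York (1974).

\end{thebibliography}
\end{document}
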